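\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Br}{Br}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The lattices that are shapes of quartic and quintic fields}
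\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which lattices are shapes of totally real number fields of degree $4$ or $5$. A lattice occurs if and only if some rescaling of it occurs over $\QQ_p$ for every prime $p$. It then occurs for infinitely many fields with Galois group $S_4$, $A_5$, or $S_5$, and finitely many completions of these fields can be prescribed. In particular, no totally real quartic or quintic field is determined by its shape. The proof moves between fields along conics on which the shape is constant. In degree $5$, these conics come from rational points on twists of the Clebsch cubic surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Projecting the ring of integers of a degree $n$ number field $K$ orthogonally to $1$ in Minkowski space gives a lattice $\OO_K^\perp$ of rank $n-1$. Its similarity class is the \emph{shape} of $K$. Terr \cite{Terr} proved that the shapes of cubic fields are equidistributed, and Bhargava and H \cite{BH} proved the same for $S_4$-quartic and $S_5$-quintic fields. Equidistribution does not say whether a given lattice is a shape, nor how many fields have that shape. For cubic fields, both questions were answered by Bhargava and Shnidman \cite[Theorem~4]{BS}. In higher degree, the answers we know of concern families with explicit integral bases. For instance, H and Harron \cite{HH} found the shapes of all Galois quartic fields and counted the cyclic ones of each shape, and Ray \cite{Ray} described the shapes of tame abelian fields.

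In this article, we determine the set of shapes of \emph{all} totally real quartic and quintic fields. The lattice $\OO_K^\perp$, with its trace form, makes sense for an \'etale algebra over $\QQ_p$. Call a lattice $\Lambda$ of rank $n-1$ \emph{locally realizable} if its Gram matrix is rational and, for every prime $p$, there is an \'etale $\QQ_p$-algebra $K_p$ of degree $n$ with $\Lambda\otimes\ZZ_p$ isometric to $\OO_{K_p}^\perp$.

\begin{theoremA}\label{thm:A}
Let $n=4$ or $5$. A positive definite lattice of rank $n-1$ is the shape of a totally real field of degree $n$ if and only if it is similar to a locally realizable lattice. In that case, it is the shape of infinitely many such fields.
\end{theoremA}

The condition is clearly necessary. Its sufficiency follows from Theorems~\ref{thm:B} and~\ref{thm:C} below.

\begin{remark}\mbox{}
\begin{enumerate}
\item Whether a lattice is a shape therefore depends only on its genus. The local condition is automatic at the primes $p>n$ where the lattice is unimodular.
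\item Every totally real quartic or quintic field shares its shape with infinitely many others. By contrast, the shape is a complete invariant among totally real $V_4$-fields \cite{HH}, and among totally real quartic or quintic fields of fundamental discriminant \cite{MSRG}.
\item Outside a fixed finite set, every prime that ramifies in a field of given shape is totally ramified (see \S\ref{sec:shape}). Such fields have density zero, so the counting theorems behind \cite{BH} do not produce them.
\item The analogous question for quadratic forms over $\QQ$ is the classical problem of characterizing trace forms; see \cite{CP,EK}. Mestre \cite{Mestre} constructed curves along which the rational trace form is constant. His curves introduce inertia of order $3$, which changes the shape.
\item Our method needs a generator whose minimal polynomial has only three critical values. A general field of degree $n\geq6$ has no evident generator of this kind, and we prove nothing in those degrees.
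\end{enumerate}
\end{remark}

\subsection{Statement of results: quartic case}
In degree $4$, the lattice may be rescaled separately at each prime.

\begin{theoremA}[see Theorem~\ref{thm:quartic}]\label{thm:B}
Let $\Lambda$ be a positive definite rational lattice of rank $3$. Suppose that, for every prime $p$, the lattice $\Lambda\otimes\ZZ_p$ is similar to $\OO_{K_p}^\perp$ for some \'etale quartic $\QQ_p$-algebra $K_p$. Then the number of totally real $S_4$-quartic fields of shape $\Lambda$ and discriminant at most $X$ is $\gg_{\Lambda,\epsilon}X^{1/6-\epsilon}$.
\end{theoremA}

\begin{remark}\mbox{}
\begin{enumerate}
\item For $p\geq5$, the hypothesis says that $\Lambda\otimes\ZZ_p$ has either one Jordan component or two of consecutive scales (Proposition~\ref{prop:tame}). At $2$ and $3$, it is a comparison with a finite list of algebras.
\item Each orthorhombic or tetragonal lattice that arises in \cite{HH} from a totally real Galois field is also the shape of infinitely many $S_4$-fields. Thus the symmetries of the shape do not detect the Galois group.
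\end{enumerate}
\end{remark}

\subsection{Statement of results: quintic case}
In degree $5$, the shape determines the quadratic resolvent.

\begin{theoremA}[see Theorem~\ref{thm:quintic}]\label{thm:C}
Let $\Lambda$ be a positive definite, locally realizable lattice of rank $4$. Let $G=A_5$ if $5\det\Lambda$ is a square, and let $G=S_5$ otherwise. Then the number of totally real quintic fields with Galois group $G$, shape $\Lambda$, and discriminant at most $X$ is $\gg_{\Lambda,\epsilon}X^{1/8-\epsilon}$.
\end{theoremA}

Here is a case where the local conditions always hold.

\begin{theoremA}\label{thm:D}
Every positive definite even lattice of rank $4$ whose determinant is squarefree and prime to $5$ is the shape of infinitely many totally real $S_5$-quintic fields.
\end{theoremA}

\begin{remark}\mbox{}
\begin{enumerate}
\item Taking $K_p=\QQ_p^5$ for all $p$ shows that the dual $A_4^*$ of the root lattice $A_4$ is the shape of infinitely many totally real $A_5$-quintic fields.
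\item In degree $5$, the rescaling cannot be chosen separately at each prime. In \S\ref{sec:example}, we give a lattice that is similar to some $\OO_{K_p}^\perp$ at every prime but is not the shape of a totally real field.
\item The asymptotics in \cite{BS,HH} suggest that the true counts in Theorems~\ref{thm:B} and~\ref{thm:C} are $X^{1/(n-1)+o(1)}$. We do not prove this.
\end{enumerate}
\end{remark}

\subsection{Outline of this article}
We fix notation in \S\ref{sec:shape}. In \S\ref{sec:conics}, we attach a conic to a polynomial with three critical values. The points of the conic give algebras with similar trace-zero forms, and a squarefree sieve controls their maximal orders. This lets us alter a global algebra at finitely many places without spoiling it elsewhere. In \S\ref{sec:quartic}, we show that in degree $4$ one such alteration suffices. In \S\ref{sec:quintic}, we treat degree $5$. There we first construct an algebra with the right rational form and restricted ramification, and then correct its lattice by a sequence of alterations. The local conditions are made explicit in \S\ref{sec:local}.

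\section{The shape of a number field}\label{sec:shape}

A \emph{lattice} is a free $\ZZ$- or $\ZZ_p$-module of finite rank with a nondegenerate symmetric bilinear form valued in $\QQ$ or $\QQ_p$. We write $\Lambda(m)$ for $\Lambda$ with its form multiplied by $m$, and we call $\Lambda'$ \emph{similar} to $\Lambda$ if it is isometric to some $\Lambda(m)$. Two lattices in the same space are \emph{homothetic} if one is a scalar multiple of the other. Put $\Lambda_p=\Lambda\otimes\ZZ_p$ and $\Lambda_\infty=\Lambda\otimes\RR$. Our reference for quadratic forms is \cite{OMeara}. We often use that, for odd $p$, a unimodular $\ZZ_p$-lattice is determined by its rank and determinant.

Let $K$ be an \'etale algebra of degree $n$ over a field $k$ of characteristic $0$, with the form $\tr(xy)$. Let $K^0$ be its trace-zero subspace and $\pr:K\to K^0$ the orthogonal projection. For $k=\QQ$ or $\QQ_p$, let $\OO_K^\perp=\pr(\OO_K)$. This is homothetic to the lattice so denoted in \cite{HH}, and its determinant is $\disc(K)/n$. For $k=\RR$, the symbol $\OO_K^\perp$ means $K^0$. If $K$ is a totally real number field, its shape is the similarity class of $\OO_K^\perp$.

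Suppose that $k=\QQ_p$ with $p>n$. Then $\OO_K=\ZZ_p\perp\OO_K^\perp$. Each factor of $K$ has the form $K_0(\pi^{1/e})$, with $K_0$ unramified and $\pi$ a uniformizer of $K_0$. Computing in the basis $\pi^{i/e}$ gives
\begin{equation}\label{eq:jordan}
\OO_K^\perp\cong U\perp U'(p),\qquad U,\ U'\text{ unimodular},
\end{equation}
where $1+\operatorname{rank}U$ is the number of orbits of inertia on the embeddings of $K$. So $\OO_K^\perp$ is similar to a unimodular lattice only if $K$ is unramified or totally ramified.

\begin{definition}
A \emph{marked algebra} over $\QQ$ or $\QQ_p$ is a pair $(K,N)$, where $K$ is an \'etale algebra and $N\subset K^0$ is a full lattice, taken up to homothety. It is \emph{standard} if $N$ is homothetic to $\OO_K^\perp$. Over $\RR$, we take $N=K^0$.
\end{definition}

A marked algebra over $\QQ$ is standard at almost every prime. If it is standard at every prime, then it is standard, because $\ZZ$ has class number one. Our goal is thus a marked algebra, standard at every prime, with $N$ similar to a given lattice.

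\section{Preliminaries on polynomials with three critical values}\label{sec:conics}

From now on, $n$ is $4$ or $5$.

\subsection{Critical points and the trace form}
Let $f\in k[x]$ be monic of degree $n$, with $f'$ separable. Let $E=k[x]/(f')$, let $\xi\in E$ be the class of $x$, and put $c=f(\xi)$. If $s\in k$ is not a critical value of $f$, let $K(s)=k[x]/(f-s)$, and let $\theta\in K(s)$ be the class of $x$. Define
\[
j_s:E\to K(s),\qquad j_s(w)=\tr_{E\otimes K(s)/K(s)}\left(\frac{w}{\theta-\xi}\right).
\]
Identities such as the following are classical in the theory of trace forms; compare \cite{CP,Serre}.

\begin{lemma}\label{lem:diag}
The map $j_s$ is an isomorphism onto $K(s)^0$. For $w\in E$,
\[
\tr\bigl(j_s(w)^2\bigr)=\tr_{E/k}\left(\frac{f''(\xi)w^2}{s-c}\right)
\qquad\text{and}\qquad \pr\bigl(\theta j_s(w)\bigr)=j_s(\xi w).
\]
\end{lemma}
\begin{proof}
We may assume that $k$ is algebraically closed. We have $\tr(1/(\theta-x))=f'(x)/(s-f(x))$. For a critical point $\xi_i$, this identity and its derivative show that $1/(\theta-\xi_i)$ has trace zero, and that its square has trace $f''(\xi_i)/(s-f(\xi_i))\neq0$. By partial fractions, these $n-1$ elements are pairwise orthogonal. Finally, $\theta/(\theta-\xi_i)=1+\xi_i/(\theta-\xi_i)$.
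\end{proof}

\subsection{A conic of algebras}
Call $f$ \emph{tricritical} if $f'$ is separable and $f$ has exactly three distinct critical values. Then $R=k[c]\subseteq E$ is an \'etale cubic algebra. Fix $\lambda\in R^\times$, and define quadratic forms $A,B,C$ on $R$ by
\[
\lambda u^2=A(u)-B(u)c+C(u)c^2.
\]
If $P$ is the minimal polynomial of $c$, then $C(u)=\tr_{R/k}(\lambda u^2/P'(c))$. So $C=0$ defines a smooth conic $\cC(f,\lambda)\subset\PP(R)$. The form $B$ vanishes on the conic exactly where $\lambda u^2$ is a scalar. There are four such geometric points, so these zeros are simple.

Call a point $u$ of the conic \emph{regular} if $u\in R^\times$ and $B(u)\neq0$. For such a point, put $s(u)=A(u)/B(u)$, so that
\begin{equation}\label{eq:conic}
\lambda u^2=B(u)\,\bigl(s(u)-c\bigr).
\end{equation}
The values $s(u)$ are precisely the $s\in k$ with $s-c\in k^\times\lambda R^{\times2}$. Write $K(u)=K(s(u))$, and define an isomorphism $\iota_u:E\to K(u)^0$ by $\iota_u(w)=j_{s(u)}(uw)$. Lemma~\ref{lem:diag} gives
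\begin{equation}\label{eq:similar}
\tr\bigl(\iota_u(w)^2\bigr)=B(u)\,\tr_{E/k}\bigl(f''(\xi)\lambda^{-1}w^2\bigr).
\end{equation}
Hence the spaces $K(u)^0$ are all similar. We now prove an integral version of this.

Call a prime $p>n$ \emph{good} for $f$ if $f$ is $p$-integral and $f'$ and $P$ have unit discriminants. Call it good for $(f,\lambda)$ if, in addition, $\lambda$ is a unit at $p$. The conic then has good reduction.

\begin{lemma}\label{lem:integral}
Let $k=\QQ_p$, with $p$ good for $(f,\lambda)$. Let $u\in\OO_R\setminus p\OO_R$ be a regular point with $v_p(B(u))\leq1$. Then $\iota_u(\OO_E)=\OO_{K(u)}^\perp$. If $B(u)$ is a unit, then $K(u)$ is unramified. Otherwise, $v_p(s(u))=-1$ and $K(u)$ is a totally ramified field.
\end{lemma}
\begin{proof}
The ring $\OO_R/p$ is reduced and has basis $1,c,c^2$. So $A(u)$ and $B(u)$ are integral and not both divisible by $p$.

Suppose that $B(u)$ is a unit. Then $\theta$ is integral, and so is
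\[
\frac{u^2}{(\theta-\xi)^2}=\frac{B(u)}{\lambda}\cdot\frac{f(\theta)-f(\xi)}{(\theta-\xi)^2},
\]
because $(x-\xi)^2$ divides $f(x)-f(\xi)$. Thus $\iota_u(\OO_E)\subseteq\OO_{K(u)}^\perp$. The smaller lattice is unimodular by \eqref{eq:similar}, and the larger one is integral. So they are equal, and $\disc K(u)$ is a unit.

Suppose that $v_p(B(u))=1$. Then $v_p(s(u))=-1$, so $\theta$ has valuation $-1/n$ and $K(u)$ is totally and tamely ramified. Now $1/(\theta-\xi)$ is integral, so we have the same inclusion. Both lattices have determinant of valuation $n-1$, so they are equal.
\end{proof}

We use the following theorem of Greaves \cite{Greaves}. Let $G$ be an integral binary form of degree at most $6$, with nonzero discriminant and $G(1,0)G(0,1)\neq0$. Fix a congruence class of pairs of integers, and suppose that no square of a prime divides all the values of $G$ on this class. Then $G$ is squarefree at $\gg Y^2$ pairs of the class in $[1,Y]^2$.

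\begin{lemma}\label{lem:sieve}
Let $k=\QQ$, and suppose that $\cC=\cC(f,\lambda)$ has a rational point. Let $T$ be a finite set of places containing $\infty$ and the primes that are not good for $(f,\lambda)$. For $v\in T$, let $\Omega_v\subset\cC(\QQ_v)$ be a nonempty open set of regular points. Then there are points $u\in\cC(\QQ)$ that lie in every $\Omega_v$ and that, suitably scaled, satisfy the hypothesis of Lemma~\ref{lem:integral} at each $p\notin T$. For these points, $|\disc K(u)|$ takes $\gg X^{1/(2n-2)-\epsilon}$ distinct values up to $X$.
\end{lemma}
\begin{proof}
Parametrize $\cC$ by a quadratic map $\varphi(t_1,t_2)$. Then $G=B\circ\varphi$ is a binary quartic form of nonzero discriminant. Enlarge $T$ so that, for $p\notin T$, the map $\varphi$ takes primitive vectors to primitive vectors and $G$ is $p$-integral with unit discriminant. At each added prime, take for $\Omega_p$ the regular points at which $B$ is a unit on primitive representatives. This set is nonempty because the reduced conic has $p+1>4$ points. Shrink each $\Omega_v$ so that the algebra $K(u)$ is constant on it up to isomorphism.

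By weak approximation and a change of variables in $\mathrm{SL}_2(\ZZ)$, we may assume that $\varphi(1,0)$ lies in every $\Omega_v$. Let $Q$ be a high power of the product of the primes in $T$, and let $H$ be a large multiple of $Q$. Whenever $t_1,t_2>0$ and $t_1\equiv1\pmod Q$, the point $u=\varphi(t_1+Ht_2,Qt_2)$ lies in every $\Omega_v$. Let $G_1$ be $G(t_1+Ht_2,Qt_2)$ divided by the $T$-part of $G(1,0)$. This form is integral, and its values at these pairs are prime to $Q$. No prime $p\notin T$ divides all these values, again because $p+1>4$.

By Greaves's theorem, $G_1$ is squarefree at $\gg Y^2$ of these pairs in $[1,Y]^2$. Such pairs are coprime, so they give points $u$ as required. By Lemma~\ref{lem:integral}, $|\disc K(u)|$ is a fixed multiple of $|G_1(t_1,t_2)|^{n-1}\ll Y^{4(n-1)}$. Each value of $G_1$ arises from $O(Y^\epsilon)$ pairs. This follows from \cite{BoSch} if $G_1$ is irreducible, and from the divisor bound otherwise.
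\end{proof}

\subsection{Steps}
Let $(K,N)$ be a marked algebra. Call $\theta\in K$ \emph{tricritical} if it generates $K$ and $f(\theta)=s$ for some tricritical $f$ and some $s\in k$. Then $K=K(s)$. The pair $(f,s)$ is unique up to adding a constant, so the conic $\cC_\theta=\cC(f,s-c)$ depends only on $\theta$. It contains the point $u=1$, at which $s(u)=s$ and $B(u)=1$.

\begin{definition}
For a regular point $u\in\cC_\theta(k)$, the passage from $(K,N)$ to $\bigl(K(u),\iota_u\iota_1^{-1}(N)\bigr)$ is called a \emph{step along $\theta$}. We also allow the \emph{trivial step}, which changes nothing and needs no $\theta$.
\end{definition}

By \eqref{eq:similar}, the new lattice is isometric to $N(B(u))$. Replacing $\theta$ by a scalar multiple gives the same steps. One kind of step will be particularly useful. Suppose that $\xi_1\in k$ is the only critical point with critical value $f(\xi_1)$. Let $u$ be $-1$ in the corresponding factor of $R$ and $1$ elsewhere. Then $K(u)=K$, and
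\begin{equation}\label{eq:reflection}
\iota_u\iota_1^{-1}\text{ is the reflection of $K^0$ in the vector }1/(\theta-\xi_1).
\end{equation}

The next proposition turns local steps into a global one.

\begin{proposition}\label{prop:move}
Let $(K,N)$ be a marked algebra over $\QQ$ that is standard outside a finite set $P$ of places, with $\infty\in P$. For each $v\in P$, choose a step from the localization of $(K,N)$ to a marked algebra $(K_v',N_v')$ over $\QQ_v$. Suppose that $K$ has tricritical elements arbitrarily close to all of the elements $\theta_v$ used in the nontrivial steps. Then there are marked algebras $(K',N')$ over $\QQ$ such that
\begin{enumerate}
\item $N'$ is similar to $N$;
\item the localization at each $v\in P$ is isomorphic to $(K'_v,N'_v)$;
\item $(K',N')$ is standard outside $P$.
\end{enumerate}
The number of such $K'$ with $|\disc K'|\leq X$ is $\gg X^{1/(2n-2)-\epsilon}$.
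\end{proposition}
\begin{proof}
The conics $\cC_\theta$ form a smooth family. Over $\QQ_v$, the result of a step is a locally constant function of $(\theta,u)$, up to isomorphism. Indeed, simple roots vary continuously, and a linear map close to the identity preserves a given $\ZZ_p$-lattice. So, if the tricritical element $\theta\in K$ is close enough to the $\theta_v$, then for each $v\in P$ there is a nonempty open set $\Omega_v\subset\cC_\theta(\QQ_v)$ of points giving $(K_v',N_v')$. For a trivial step, it is a neighbourhood of $1$.

Choose a finite set $T\supseteq P$ outside which all primes are good and $N_p=\iota_1(\OO_E\otimes\ZZ_p)$. For $p\in T\setminus P$, let $\Omega_p$ be a neighbourhood of $1$ on which the step changes nothing. Now apply Lemmas~\ref{lem:sieve} and~\ref{lem:integral}.
\end{proof}

\section{The shapes of quartic fields}\label{sec:quartic}

This section proves the following theorem, which allows any signature. Theorem~\ref{thm:B} is the case $K_\infty=\RR^4$, $S=\{\infty\}$.

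\begin{theorem}\label{thm:quartic}
Let $\Lambda$ be a $\ZZ$-lattice of rank $3$. For each place $v$, let $K_v$ be an \'etale quartic $\QQ_v$-algebra with $\OO_{K_v}^\perp$ similar to $\Lambda_v$. Let $S$ be a finite set of places. Then there are $\gg X^{1/6-\epsilon}$ $S_4$-quartic fields $K$ with $|\disc K|\leq X$ such that $\OO_K^\perp$ is similar to $\Lambda$ and $K\otimes\QQ_v\cong K_v$ for all $v\in S$.
\end{theorem}

\subsection{Joining two local algebras}
The following lemma is modelled on the classical fact that two general points of the quintic del Pezzo threefold lie on a conic.

\begin{lemma}\label{lem:join}
Let $(K_1,N_1)$ and $(K_2,N_2)$ be marked quartic algebras over $k=\QQ_v$, with $N_1$ and $N_2$ similar. Then a single step leads from the first to the second.
\end{lemma}
\begin{proof}
For a quartic algebra $K$ and $\theta\in K^0$, let $m_\theta$ be the self-adjoint operator $y\mapsto\pr(\theta y)$ on $K^0$. If $f$ is the characteristic polynomial of $\theta$, then that of $m_\theta$ is $f'/4$. This holds for general $\theta$ by Lemma~\ref{lem:diag}, and hence for all $\theta$. Over $\bar k$, the space $K^0$ has an orthogonal basis $w_1,w_2,w_3$ with $w_i^2=1$ and $w_1w_2=w_3$. For $\theta=\sum\theta_iw_i$,
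\[
m_\theta=\begin{pmatrix}0&\theta_3&\theta_2\\ \theta_3&0&\theta_1\\ \theta_2&\theta_1&0\end{pmatrix}.
\]
So the $m_\theta$ form a $3$-dimensional subspace $\cM(K)$ of the $5$-dimensional space of traceless self-adjoint operators. Its orthogonal complement under the trace pairing is the space $\cD$ of traceless diagonal matrices.

For any similitude $\phi:K_1^0\to K_2^0$, the spaces $\cM(K_1)$ and $\phi^{-1}\cM(K_2)\phi$ therefore meet nontrivially. Call $\phi$ \emph{general} if they meet in a line, spanned by $m_\theta=\phi^{-1}m_{\theta'}\phi$ with $\theta$ tricritical and $\theta'$ a generator of $K_2$. This is a Zariski open condition.

We claim that general similitudes exist over $\bar k$. Identify $K_1$ with $K_2$, and choose a tricritical $\theta$ with the $\theta_i^2$ distinct and nonzero. Let $y=1/(\theta-\xi_1)$, where $\xi_1$ is a critical point. This is an eigenvector of $m_\theta$, and none of its coordinates vanishes. For example, $y_1=0$ would force $y_2^2=y_3^2\neq0$ and then $\theta_2^2=\theta_3^2$. The reflection $\tau$ in $y$ commutes with $m_\theta$, and it sends no coordinate axis to a coordinate axis. A nonzero element of $\cD$ has a one-dimensional eigenspace, which is a coordinate axis. Hence $\cD\cap\tau\cD\tau=0$. So the intersection of the orthogonal complements is a line, and $\tau$ is general.

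Now choose a similitude $\phi_0$ over $k$ with $\phi_0(N_1)=N_2$. As $\dim K_1^0$ is odd, every similitude over $\bar k$ is a scalar multiple of $\phi_0\gamma$ with $\gamma\in\mathrm{SO}(K_1^0)$. Every neighbourhood of the identity in $\mathrm{SO}(K_1^0)(k)$ is Zariski dense. So there is a general $\phi$ over $k$ with $\phi(N_1)=N_2$.

Let $\theta$ and $\theta'$ be as above, and let $f$ be the characteristic polynomial of $\theta$. That of $\theta'$ has the same derivative, so it is $f-s$ for some $s$. Thus $K_1=K(0)$ and $K_2=K(s)$. By Lemma~\ref{lem:diag}, the map $j_s^{-1}\phi j_0$ commutes with multiplication by $\xi$. It is therefore multiplication by some $u\in E^\times=R^\times$. If $\beta$ is the multiplier of $\phi$, the same lemma gives $-cu^2=\beta(s-c)$. Hence $u$ is a regular point of $\cC_\theta$, with $K(u)=K_2$ and $\iota_u\iota_1^{-1}=\phi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quartic}}
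Choose two primes $p>3$ outside $S$ at which $\Lambda$ is unimodular. Replace $K_p$ there by unramified algebras whose Frobenius elements are a $4$-cycle and a $3$-cycle, and add these primes to $S$. This preserves the hypothesis, since all unimodular ternary $\ZZ_p$-lattices are similar. Any algebra with these two completions is an $S_4$-field.

Diagonalize $\Lambda\otimes\QQ$ as $\langle\alpha_1,\alpha_2,\alpha_3\rangle$. The biquadratic algebra $K=\QQ[x,y]/(x^2-\alpha_2\alpha_3,\,y^2-\alpha_1\alpha_3)$ has $K^0\cong\langle\alpha_2\alpha_3,\alpha_1\alpha_3,\alpha_1\alpha_2\rangle$, which is similar to $\Lambda\otimes\QQ$. So $K^0$ contains a lattice $N$ similar to $\Lambda$. Let $P$ consist of $S$, $\infty$, and the primes where $(K,N)$ is not standard. For $v\in P$, Lemma~\ref{lem:join} gives a step to $(K_v,\OO_{K_v}^\perp)$. The tricritical elements form a nonempty Zariski open subset of $K$, so they satisfy weak approximation. Proposition~\ref{prop:move} now produces the required fields.\qed

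\section{The shapes of quintic fields}\label{sec:quintic}

This section proves the following theorem, which contains Theorem~\ref{thm:C}.

\begin{theorem}\label{thm:quintic}
Let $\Lambda$ be a $\ZZ$-lattice of rank $4$. For each place $v$, let $K_v$ be an \'etale quintic $\QQ_v$-algebra with $\OO_{K_v}^\perp$ isometric to $\Lambda_v$. Let $S$ be a finite set of places. Then there are $\gg X^{1/8-\epsilon}$ quintic fields $K$ with $|\disc K|\leq X$ such that $\OO_K^\perp$ is similar to $\Lambda$, $K\otimes\QQ_v\cong K_v$ for all $v\in S$, and the Galois group of $K$ contains $A_5$. This group is $A_5$ exactly when $5\det\Lambda$ is a square.
\end{theorem}

For a quintic algebra $K$ over $k$, let $\delta=\det K^0$, so that $\delta\equiv5\disc K$ modulo squares. Let $F=k[x]/(x^2-\delta)$. Steps do not change $F$, because $K^0$ has even dimension.

\subsection{Preliminary calculations}
We use the polynomials
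\[
f=f_{a,b}=x\,g(x)^2,\qquad g=x^2+ax+b.
\]
We have $f'=gh$ with $h=5x^2+3ax+b$. Put
\[
d=9a^2-20b,\qquad\psi=a^2-5b,\qquad L=k[x]/(h).
\]
The two roots of $g$ have critical value $0$. Let $\xi_1,\xi_2$ be the roots of $h$, and let $\eta_i=f(\xi_i)$ be their critical values. These are the two conjugates of an element $\eta\in L$. From $a=-\frac53(\xi_1+\xi_2)$ and $b=5\xi_1\xi_2$, we get $g(\xi_1)=-\frac23\xi_1(\xi_1-5\xi_2)$. Hence
\begin{equation}\label{eq:eta}
\eta_1\eta_2=\frac{16\,b^3(a^2-4b)^2}{5^5},\qquad(\eta_1-\eta_2)^2=\frac{16\,d^3\psi^2}{5^{10}},\qquad\disc(f-s)=5^5s^2\Nm(s-\eta).
\end{equation}
So $f$ is tricritical exactly when $b(a^2-4b)d\psi\neq0$, and we then call $(a,b)$ \emph{nondegenerate}. In that case $R=k\times L$ and $c=(0,\eta)$. By \eqref{eq:eta},
\begin{equation}\label{eq:delta}
\det K(s)^0\equiv\Nm(1-\eta/s)\pmod{k^{\times2}}.
\end{equation}

\subsection{The Clebsch surface}
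Let $\cX\subset\PP(K^0)$ be the cubic surface $\tr(z^3)=0$. It is a twist of the Clebsch diagonal surface. A point $z$ of $\cX$ has characteristic polynomial $x^5+ax^3+bx-t$, and we regard $a,b,t,\psi$ as forms on $\cX$. Call $z\in K^0$ a \emph{Hermite element} if $\tr(z^3)=0$, this polynomial is separable, $t\neq0$, and $(a,b)$ is nondegenerate. This normal form goes back to Hermite; Coray \cite{Coray} studied it by means of $\cX$.

If $z$ is a Hermite element, then $\theta=z^2$ satisfies $f_{a,b}(\theta)=t^2$. It generates $K$, since $z=t/g(\theta)$, so it is tricritical. Conversely, suppose that $K=K(s)$ for a nondegenerate $f_{a,b}$. Then
\begin{equation}\label{eq:hermite}
z=s/g(\theta)\quad\text{satisfies}\quad z^2=s\theta\quad\text{and}\quad z^5+asz^3+bs^2z-s^3=0,
\end{equation}
so $z$ is a Hermite element.

We recall the geometry of $\cX$ over $\bar k$; see \cite[\S9.5]{Dolgachev}. It is smooth. The divisor $t=0$ consists of the $15$ lines obtained from $(x,-x,y,-y,0)$ by permuting coordinates. The divisor $\psi=0$ consists of the $12$ lines obtained in the same way from $(x\zeta^j+y\zeta^{-j})_{j\bmod5}$, where $\zeta$ is a primitive fifth root of unity. These are all $27$ lines, and the same description holds in characteristic $p>5$. The $12$ lines form a double-six, whose two sixes are the orbits of $A_5$. Odd permutations exchange the sixes. So does $\zeta\mapsto\zeta^2$, since doubling is an odd permutation of $\ZZ/5\ZZ$. Thus the Galois group of $k$ acts on the pair of sixes through the quadratic character of $F$.

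We will not need weak approximation for $\cX$ itself. It is enough to approximate the following points.

\begin{definition}
A Hermite element $z$ is \emph{accessible} if it lies on a line, defined over $k$ and not contained in $\cX$, whose residual intersection with $\cX$ is isomorphic to $\operatorname{Spec}F$. A step is \emph{admissible} if it is trivial, or is along a scalar multiple of $z^2$ with $z$ accessible.
\end{definition}

\begin{lemma}\label{lem:clebsch}\mbox{}
\begin{enumerate}
\item Accessible elements are Zariski dense in $\cX$. If $\delta$ is a square, then every Hermite element is accessible.
\item Let $k=\QQ$. Accessible elements $z_v\in K\otimes\QQ_v$, given at finitely many places, can be simultaneously approximated by Hermite elements of $K$. So Proposition~\ref{prop:move} applies to admissible steps.
\item If $z$ is accessible, then $\psi(z)$ is a norm from $F$.
\end{enumerate}
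\end{lemma}
\begin{proof}
Over each factor of $F$, we can contract one of the sixes to get a Severi--Brauer surface. The ten points obtained from $(1,-1,0,0,0)$ by permuting coordinates give a zero-cycle of degree prime to $3$. So this surface is $\PP^2$, and $\cX$ is rational over each factor of $F$.

Send $y\in\cX(F)$ to the third point of $\cX$ on the line through $y$ and its conjugate $\bar y$. This defines a dominant rational map $\operatorname{Res}_{F/k}\cX\dashrightarrow\cX$. It is regular where $y\neq\bar y$ and the line is not in $\cX$. The accessible elements are the Hermite elements in the image of this locus. The source is $k$-rational, which gives the density in (1). It also satisfies weak approximation, which gives (2) after rescaling. If $\delta$ is a square, then $\cX(k)$ is Zariski dense. The line joining a given $z$ to a general point of $\cX(k)$ then shows that $z$ is accessible.

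For (3), we may assume that $F$ is a field. Let $\ell$ be a nonzero linear form, and consider the quaternion class $\beta=(\delta,\psi/\ell^4)\in\Br k(\cX)$. The function field of each component of $\psi=0$ contains $F$. So $\beta$ has no residues and lies in $\Br\cX$. It can therefore be evaluated on zero-cycles, and the value depends only on the rational equivalence class \cite[Chapter~6]{CTS}.

Let $Z$ be the intersection of the curve $t=0$ with a general plane. At a closed point of $Z$, the characteristic polynomial is $x(x^4+ax^2+b)$, whose discriminant is $16b^3(a^2-4b)^2\neq0$. So $5b\equiv\delta$ modulo squares in the residue field, and $\psi=a^2-5b$ has the form $a^2-\delta w^2$. Hence $\beta(Z)=0$. The cycle $Z$ is rationally equivalent to five times a line section of $\cX$, and $2\beta=0$. So $\beta$ vanishes on every line section. It also vanishes on a closed point with residue field $F$. Therefore $\beta(z)=0$.
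\end{proof}

\subsection{Steps at unramified primes}
Here we correct the lattice without changing the algebra.

\begin{lemma}\label{lem:unram}
There is an absolute constant $p_0>5$ with the following property. Let $p\geq p_0$, and let $(K,N)$ be a marked quintic algebra over $\QQ_p$ with $K$ unramified and $N$ unimodular. Then finitely many admissible steps lead from $(K,N)$ to $(K,\OO_K^\perp)$.
\end{lemma}
\begin{proof}
\emph{A family of reflections.} The polynomial $f_{1,0}=x^3(x+1)^2$ has prime degree, and its nonzero critical value is taken at one simple critical point. So its geometric monodromy group over $\FF_p$ contains a transposition and is $S_5$. By the Chebotarev density theorem for function fields, if $p$ is large, then there is an $s_0\in\ZZ_p^\times$ with $\OO_K/p\cong\FF_p[x]/(f_{1,0}-s_0)$.

Fix $\xi_2=-3/5$, let $\xi_1$ vary in $p\ZZ_p\setminus\{0\}$, and let $s$ vary in $s_0+p\ZZ_p$. The pair $a=-\frac53(\xi_1+\xi_2)$, $b=5\xi_1\xi_2$ is nondegenerate and congruent to $(1,0)$ modulo $p$. By Hensel's lemma, there is a generator $\theta$ of $\OO_K$, analytic in the parameters, with $f_{a,b}(\theta)=s$.

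The element $z$ of \eqref{eq:hermite} is accessible. Indeed, $t(z)$ and $\psi(z)$ are units, so the reduction of $z$ is on none of the $27$ lines of the smooth surface $\cX_{\FF_p}$. The lines through $z$ form a projective plane, and the discriminant of the residual intersection is a quartic form $\Delta$ on this plane. Projection from a point on no line of a smooth cubic surface is branched along a smooth quartic curve. So $\Delta$ is smooth modulo $p$. For large $p$, there is a line over $\FF_p$ transverse to this curve. The Hasse bound for the genus one curve $w^2=\delta\Delta$ over that line shows that $\delta\Delta$ takes a nonzero square value modulo $p$. Here $\delta$ is taken to be a unit. Lifting gives the required line through $z$.

By \eqref{eq:reflection}, the reflection $\tau_y$ in $y=1/(\theta-\xi_1)$ is thus an admissible step. The element $y$ is a unit of $\OO_K$, and Lemma~\ref{lem:diag} gives
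\[
\tr(y^2)=\frac{g(\xi_1)h'(\xi_1)}{s-\eta_1}\in-\frac{6\xi_1}{s_0}\,(1+p\ZZ_p).
\]
So $\tr(y^2)$ takes values in every square class of $\QQ_p^\times$, and $\tau_y$ is unbounded as $\xi_1\to0$. Let $\Gamma$ be the closed subgroup of $\mathrm{O}(K^0)$ generated by these reflections. We show that $\Gamma=\mathrm{O}(K^0)$.

\emph{The group $\Gamma$ is open.} It is a $p$-adic Lie subgroup. Fix $\xi_1$, and differentiate $\tau_{y(s_1)}\tau_{y(s)}$ at $s=s_1$. This shows that the Lie algebra of $\Gamma$ contains all the elements $y\wedge\partial_sy$ of $\bigwedge^2K^0\cong\mathfrak{so}(K^0)$. Over $\overline{\QQ}_p$, identify $K^0$ with the standard representation of $S_5$. The Galois closure of the cover $f(x)=s$ is an irreducible curve with group $S_5$, for the same reason as above. Both $y$ and $y\wedge\partial_sy$ are equivariant rational maps on this curve, and our values of $s$ give infinitely many of its points. So the span of the elements $y\wedge\partial_sy$ is $S_5$-stable. It is nonzero, since otherwise the values of $y$ would span an $S_5$-stable line. The exterior square of the standard representation is irreducible, so the span is all of $\mathfrak{so}(K^0)$.

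\emph{The group $\Gamma$ is everything.} Since $K^0$ contains a unimodular lattice, $\mathrm{Spin}(K^0)(\QQ_p)=\mathrm{SL}_2(F)$. The image of this group has finite index in $\mathrm{O}(K^0)$, so the preimage $\widetilde\Gamma$ of $\Gamma$ is open and unbounded. By a theorem of Tits \cite{Prasad}, every proper open subgroup of $\mathrm{SL}_2$ over a $p$-adic field is bounded. If $F$ is a field, this gives $\widetilde\Gamma=\mathrm{SL}_2(F)$. If $F=\QQ_p\times\QQ_p$, then $\widetilde\Gamma$ surjects onto one factor. Its intersection with that factor is open and normal, so it is the whole factor. The reflections in $\Gamma$ exchange the two factors, so again $\widetilde\Gamma=\mathrm{SL}_2(F)$. Thus $\Gamma$ contains the spinor kernel. It also contains reflections of every spinor norm, so $\Gamma=\mathrm{O}(K^0)$.

Finally, $N$ and $\OO_K^\perp$ are unimodular lattices in the same space, so they are isometric. The set of $\gamma\in\mathrm{O}(K^0)$ with $\gamma N=\OO_K^\perp$ is therefore nonempty and open. It contains a finite product of the reflections $\tau_y$.
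\end{proof}

\subsection{Steps at ramified primes}
For $p>5$, call a quintic $\QQ_p$-algebra \emph{removable} if $\delta$ is a square and the algebra is either a totally ramified field or of the form $\QQ_p\times\QQ_p[y]/(y^4-\kappa)$ with $v_p(\kappa)=2$.

\begin{lemma}\label{lem:remove}
Let $(K,N)$ be a marked algebra over $\QQ_p$, with $K$ removable and $N$ similar to a unimodular lattice. Then one admissible step leads to a marked algebra $(K',N')$ with $K'$ unramified and $N'$ unimodular.
\end{lemma}
\begin{proof}
We first write $K\cong K(s)$ for a nondegenerate $f_{a,b}$, with $1-\eta/s\in L^{\times2}$. If $K=\QQ_p(\pi^{1/5})$, take any nondegenerate $(a,b)$, and take $s=\pi^{-1-5m}$ with $m$ large. Krasner's lemma gives $K(s)\cong K$.

In the other case, start with $f_{-2,1}=x(x-1)^4$ and $s=\kappa$. One root of $f-s$ lies in $p\ZZ_p$. In the remaining quartic factor, $x$ is a principal unit, and $y=(x-1)x^{1/4}$ is a generator with $y^4=\kappa$. So $\QQ_p[x]/(f-s)\cong K$. Here $h=(x-1)(5x-1)$. Perturb $(a,b)$ slightly to a nondegenerate pair. The algebra is unchanged, $L$ is split, and one critical value $\eta_1$ is close to $0$. So $1-\eta_1/s$ is a square. Then $1-\eta_2/s$ is a square too, by \eqref{eq:delta}.

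In both cases, $s-c\in sR^{\times2}$. Let $s'=p^{-5m'}$ with $m'$ large. Then $s'-c\in s'R^{\times2}$, and $K(s')\cong\QQ_p[x]/(x^5-1)$ is unramified. By \eqref{eq:conic}, there is a point $u\in\cC_\theta(\QQ_p)$ with $s(u)=s'$ and $B(u)=s/s'$. Choose the parity of $m'$ so that $N(s/s')$ has scale of even valuation. The new lattice is then homothetic to a unimodular one. The step is admissible by \eqref{eq:hermite} and Lemma~\ref{lem:clebsch}(1).
\end{proof}

\subsection{A first global algebra}
We now construct the starting point for these steps.

\begin{proposition}\label{prop:start}
In the situation of Theorem~\ref{thm:quintic}, suppose that $S$ contains $\infty,2,3,5$, and the primes where $\Lambda$ is not unimodular. Then there is an \'etale quintic $\QQ$-algebra $K$ such that
\begin{enumerate}
\item $K\otimes\QQ_v\cong K_v$ for $v\in S$;
\item $K^0$ is isometric to $\Lambda\otimes\QQ$;
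\item $K\otimes\QQ_p$ is unramified or removable for every $p\notin S$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\delta=\det\Lambda$ and $F=\QQ[x]/(x^2-\delta)$. Each $p\notin S$ is either \emph{split} or \emph{inert} in $F$. We write $(\ ,\ )_v$ for the Hilbert symbol.

\smallskip
\emph{Part 1: choosing the polynomial.} For $v\in S$, choose an accessible element of $K_v$ with $a_v\neq0$, and let $(a_v,b_v,t_v)$ be its invariants. Then $K_v\cong K(s_v)$ for the polynomial $f_{a_v,b_v}$ and $s_v=t_v^2$. By Lemma~\ref{lem:clebsch}(3), $a_v^2-5b_v=\Nm\nu_v$ for some $\nu_v\in F\otimes\QQ_v$. By \eqref{eq:delta}, $\delta$ is a norm from $\QQ_v[\sqrt{d_v}]$, where $d_v=9a_v^2-20b_v$. By the symmetry of the Hilbert symbol, $d_v=\Nm\mu_v$ for some $\mu_v\in F\otimes\QQ_v$. Thus $\Nm\mu_v-4\Nm\nu_v=5a_v^2$.

Fix a split prime $p_1\notin S$. Choose $a\in\QQ^\times$ close to every $a_v$ and integral outside $S\cup\{p_1\}$. Consider the affine quadric
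\[
\Nm\mu-4\Nm\nu=5a^2.
\]
Its left side is the reduced norm of the split quaternion algebra $(\delta,4)$, so the quadric is isomorphic to $\mathrm{SL}_2$. It therefore has strong approximation away from $p_1$. At $v\in S$, it has the point $(a/a_v)(\mu_v,\nu_v)$. At each prime outside $S\cup\{p_1\}$ it has integral points, and if the prime divides $a$ it has one with $\nu=1$. Choose a rational point that is integral outside $S\cup\{p_1\}$ and close to these chosen points, both at $S$ and at the inert primes outside $S$ dividing $a$. Put $b=(a^2-\Nm\nu)/5$. Then $(a,b)$ is close to $(a_v,b_v)$ for $v\in S$, and $\psi=\Nm\nu$ and $d=\Nm\mu$. Hence, for every inert $p\notin S$,
\begin{equation}\label{eq:inert}
a,b\in\ZZ_p\text{ are not both divisible by $p$, and $v_p(d)$ and $v_p(\psi)$ are even.}
\end{equation}
Fix $f=f_{a,b}$. If the approximation is close enough, then $f$ is tricritical and $K(s_v)\cong K_v$ still holds for $v\in S$.

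\smallskip
\emph{Part 2: local parameters outside $S$.} We claim that, for each $p\notin S$, there is an $s_p\in\QQ_p^\times$ such that $K(s_p)$ is unramified and
\begin{equation}\label{eq:sv}
\Nm(1-\eta/s_p)\in\delta\,\QQ_p^{\times2}\qquad\text{and}\qquad(\delta,s_p)_p=1.
\end{equation}
Note that the $s_v$ with $v\in S$ also satisfy \eqref{eq:sv}. If $p$ is split, take $s_p=p^{-5m}$ with $m$ large.

Let $p$ be inert. By \eqref{eq:inert}, $\xi_1$ and $\xi_2$ are integral and lie in an unramified extension. By \eqref{eq:eta}, the valuation of $\eta_1-\eta_2$ is $j=\frac32v_p(d)+v_p(\psi)$. Put $s_p=\frac12(\eta_1+\eta_2)+p^j\sigma$, where $\sigma\in\ZZ_p$ is chosen so that
\[
p^{-2j}\Nm(s_p-\eta)=\sigma^2-\tfrac14p^{-2j}(\eta_1-\eta_2)^2
\]
is a nonsquare unit. At least $(p-1)/2$ classes of $\sigma$ modulo $p$ have this property. Each $s_p-\eta_i$ then has valuation exactly $j$.

If $j=0$, choose $\sigma$ so that $s_p$ is a unit. Then $\disc(f-s_p)$ is a unit, and the claim holds. Suppose that $j>0$. By \eqref{eq:inert} and $d-4\psi=5a^2$, the prime $p$ divides exactly one of $d$ and $\psi$, and it does not divide $b(a^2-4b)$. So the $\eta_i$, the $g(\xi_i)$, and $s_p$ are units, and \eqref{eq:sv} holds. The only multiple roots of $f-s_p$ modulo $p$ are the reductions of the $\xi_i$. We check that the roots near them lie in the maximal unramified extension.
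\begin{itemize}
\item If $p\mid\psi$, then $j$ is even and $\xi_1\not\equiv\xi_2\pmod p$. Each $\xi_i$ gives a double root. The polynomial $p^{-j}\bigl(f(\xi_i+p^{j/2}x)-s_p\bigr)$ reduces to a separable quadratic.
\item If $v_p(d)=2i>0$, then $j=3i$ and there is one triple root. The polynomial $p^{-j}\bigl(f(\xi_1+p^ix)-s_p\bigr)$ has derivative $5g(\xi_1+p^ix)\,x\,\bigl(x-p^{-i}(\xi_2-\xi_1)\bigr)$. So it reduces to a cubic whose critical values are the reductions of the units $p^{-j}(\eta_1-s_p)$ and $p^{-j}(\eta_2-s_p)$. This cubic is separable.
\end{itemize}
Hensel's lemma now proves the claim.

\smallskip
\emph{Part 3: choosing the conic.} Since $d$ is a norm from $F$, there is an $\alpha\in L^\times$ with $\Nm\alpha=\delta$. Let $T\supseteq S$ be a finite set of places outside which every prime is good for $(f,(1,\alpha))$. For $v\in T$, the element $(1-\eta/s_v)/\alpha$ has square norm. By Hilbert's Theorem 90, it lies in $r_v(L\otimes\QQ_v)^{\times2}$ for some $r_v\in\QQ_v^\times$. By Dirichlet's theorem, there are a prime $q\notin T$ and an $r\in\QQ^\times$ such that $r\in r_v\QQ_v^{\times2}$ for $v\in T$, and $r/q$ is a unit outside $T$.

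Put $\lambda=(1,r\alpha)$. For $v\in T$, the conic $\cC(f,\lambda)$ has a $\QQ_v$-point $u_v$ with $s(u_v)=s_v$. It has good reduction outside $T\cup\{q\}$. It thus has local points at all places except possibly $q$. By Hilbert reciprocity and the Hasse principle, it has a rational point. Apply Lemma~\ref{lem:sieve} to $T\cup\{q\}$, with small neighbourhoods of the $u_v$ for $v\in T$. Let $u$ be a resulting point, and put $s=s(u)$ and $K=K(s)$. Then (1) holds, and $K$ is unramified at the primes of $T\setminus S$. By \eqref{eq:conic}, $1-\eta/s\in r\alpha L^{\times2}$. So $\det K^0\equiv\delta$ modulo squares.

Let $p\notin T\cup\{q\}$, and scale $u$ as in Lemma~\ref{lem:integral}. Note that $A(u)$ is the square of the first coordinate of $u\in\QQ\times L$. If $B(u)$ is a unit, then $K$ is unramified at $p$ and $v_p(s)$ is even. Otherwise, $K$ is totally ramified at $p$ and $1-\eta/s\equiv1\pmod p$. Then $p$ is split, so $K\otimes\QQ_p$ is removable. In both cases, $(\delta,s)_p=1$.

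\smallskip
\emph{Part 4: the prime $q$.} The element $1-\eta/s$ has odd valuation at each prime of $L$ above $q$. Since $q$ is good for $f$, the $\eta_i$ are units with distinct reductions. This rules out $v_q(s)\leq0$. So $v_q(s)$ is positive, and it is odd. We have seen that $(\delta,s)_v=1$ for all $v\neq q$. The product formula gives $(\delta,s)_q=1$, so $q$ is split.

Next, $K^0$ and $\Lambda\otimes\QQ$ have the same determinant, and they are isometric at every $v\neq q$. For $v\in S$, this is the hypothesis. At the other unramified primes, both spaces contain unimodular lattices. At the totally ramified primes outside $S$, both are similar to a unimodular form of square determinant, so both are hyperbolic. By the product formula for Hasse invariants, they are also isometric at $q$. The Hasse--Minkowski theorem gives (2). In particular, $K^0\otimes\QQ_q$ is hyperbolic.

It remains to see that $K\otimes\QQ_q$ is removable. Let $M=\QQ_q[x]/(g)$, an unramified quadratic algebra, and let $\xi_0\in M$ be the class of $x$. We have $f-s\equiv xg^2\pmod q$. Expanding $f$ at $\xi_0$ gives
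\[
K\otimes\QQ_q\cong\QQ_q\times M[\sqrt\pi],\qquad\pi=s\xi_0.
\]
The trace-zero form is the orthogonal sum of a unimodular binary form and the form $2\tr_{M/\QQ_q}(\pi m^2)$ on $M$. The latter is an odd power of $q$ times a unimodular form. As the sum is hyperbolic, Springer's theorem shows that both summands are hyperbolic. So there is an $m\in M^\times$ with $\tr_{M/\QQ_q}(\pi m^2)=0$. The element $y=m\sqrt\pi$ generates $M[\sqrt\pi]$, and $y^4=(\pi m^2)^2$ lies in $\QQ_q$ and has valuation congruent to $2$ modulo $4$. Rescaling $y$ by a power of $q$ proves (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quintic}}
Enlarge $S$ to contain $\infty$, all primes less than $p_0$, and the primes where $\Lambda$ is not unimodular. Choose two more primes $p$ at which $5\det\Lambda$ is a square. Replace $K_p$ there by unramified algebras whose Frobenius elements are a $5$-cycle and a $3$-cycle, and add these primes to $S$. These algebras have square discriminant, so $\OO_{K_p}^\perp\cong\Lambda_p$ still holds. Any algebra with these two completions is a field whose Galois group contains $A_5$.

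Let $K$ be given by Proposition~\ref{prop:start}. For each prime $p\in S$, there is an isometry of $\Lambda_p$ onto $\OO_K^\perp\otimes\ZZ_p$. Every $\ZZ_p$-lattice is preserved by some reflection, and special orthogonal groups satisfy weak approximation \cite[\S\S91, 101]{OMeara}. So we may choose the isometry $\Lambda\otimes\QQ\to K^0$ in such a way that the image $N$ of $\Lambda$ agrees with $\OO_K^\perp$ at all primes of $S$.

Let $P$ be the union of $S$ and the finite set of primes where $(K,N)$ is not standard. For $p\in P\setminus S$, the lattice $N_p$ is unimodular and $K\otimes\QQ_p$ is unramified or removable. By Lemmas~\ref{lem:remove} and~\ref{lem:unram}, a finite sequence of admissible steps leads from the localization at $p$ to a standard marked algebra. Pad these sequences with trivial steps to a common positive length, and use only trivial steps at the places of $S$.

By Lemma~\ref{lem:clebsch}(2), we can apply Proposition~\ref{prop:move} to the first steps, then to the second steps, and so on. Each application preserves the similarity class of the lattice, the localizations at $S$, and standardness outside $P$. The last one produces $\gg X^{1/8-\epsilon}$ fields $K'$ with $|\disc K'|\leq X$, each with a marking that is similar to $\Lambda$ and standard at every prime. So $\OO_{K'}^\perp$ is similar to $\Lambda$. Finally, $\disc K'\equiv5\det\Lambda$ modulo squares, which determines the Galois group.\qed

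\section{The local conditions}\label{sec:local}

\subsection{Primes larger than the degree}
\begin{proposition}\label{prop:tame}
Let $p>n$. A $\ZZ_p$-lattice of rank $n-1$ is similar to $\OO_K^\perp$ for some \'etale $\QQ_p$-algebra $K$ of degree $n$ if and only if it is similar to $U\perp U'(p)$ with $U$ and $U'$ unimodular. If $U'$ has rank at most $2$, then $U\perp U'(p)$ is itself isometric to some $\OO_K^\perp$.
\end{proposition}
\begin{proof}
Necessity is \eqref{eq:jordan}. Conversely, we may assume that $U\neq0$. Let $r$ be the rank of $U'$. We must realize the given determinants of $U$ and $U'$.

For $r=0$, use unramified algebras, whose discriminants take both unit square classes. For $r=1$, use the product of $\QQ_p(\sqrt\pi)$ with an unramified algebra of degree $n-2$. The discriminant of the latter controls $\det U$, and $\pi$ controls $\det U'$. For $r=2$, use $M[\sqrt\pi]\times\QQ_p^{n-4}$, where $M$ is an unramified quadratic algebra and $\pi\in p\OO_M^\times$. Here $\disc M$ controls $\det U$, and $\Nm(\pi/p)$ then controls $\det U'$. For $r=3$ and $n=5$, use $\QQ_p\times\QQ_p(\pi^{1/4})$. Rescaling by a unit matches $U$, which has rank one, and $\pi$ controls $\det U'$.
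\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}\label{sec:even}
We show that $\Lambda(5)$ is locally realizable. Theorem~\ref{thm:C} then applies, and $5\det\Lambda$ is not a square.

An even lattice of rank $4$ has determinant $0$ or $1$ modulo $4$, so $\det\Lambda$ is odd. Thus $\Lambda(5)_2$ is even and unimodular. There are two such $\ZZ_2$-lattices of rank $4$, with determinants $1$ and $5$. If $K$ is unramified over $\QQ_2$, then $\OO_K=\ZZ_2\perp\OO_K^\perp$, and $\OO_K^\perp$ is even because $\tr(x^2)\equiv\tr(x)\pmod2$. Both determinants occur.

At $5$, take the field defined by the Eisenstein polynomial $x^5+5ax+5$, with $a$ a unit. Its different is $(5)$, and its discriminant is $5^5(256a^5+625)$. So $\OO_K$ is a unimodular lattice with form scaled by $5$. The vector $1$, of norm $5$, splits off. Hence $\OO_K^\perp\cong U(5)$ with $U$ unimodular of determinant $a$, and this can be any unit square class.

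At any other prime, $\Lambda(5)_p\cong U\perp U'(p)$ with $U'$ of rank at most $1$. The algebras used for $r\leq1$ in Proposition~\ref{prop:tame} realize these lattices, and they do so for $p=3$ as well.\qed

\subsection{A reciprocity obstruction}\label{sec:example}
Let $p=241$, and let $\Lambda$ be the lattice whose Gram matrix is the adjugate of
\[
\begin{pmatrix}2&0&0&1\\0&2&1&0\\0&1&4&1\\1&0&1&18\end{pmatrix}.
\]
The displayed matrix is even and positive definite, with determinant $p$. So $\Lambda$ is even and unimodular away from $p$, and $\Lambda_p\cong\langle14\rangle\perp U'(p)$ with $U'$ unimodular of rank $3$. By Proposition~\ref{prop:tame} and \S\ref{sec:even}, $\Lambda$ is similar to some $\OO_{K_\ell}^\perp$ at every prime $\ell$.

Suppose that $\Lambda(m)\cong\OO_K^\perp$ for a totally real quintic field $K$, so that $m>0$. By \eqref{eq:jordan}, $m$ is a unit at $p$, and inertia at $p$ has cycle type $(4,1)$ or $(3,2)$. The unimodular component of $\OO_K^\perp$ at $p$ is then $\langle4/5\rangle$ or $\langle6/5\rangle$. Since $2$, $3$, and $5$ are squares modulo $p$, it follows that $14m$ is a square modulo $p$.

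On the other hand, let $\ell>5$ be a prime with $v_\ell(m)\neq0$. By \eqref{eq:jordan}, $K$ is totally ramified at $\ell$, so $\disc K\in5\,\QQ_\ell^{\times2}$. Hence $\det\Lambda=p^3$ is a square modulo $\ell$. By quadratic reciprocity, $\ell$ is a square modulo $p$. So $m$ is a square modulo $p$, whereas $14$ is not. This contradiction shows that $\Lambda$ is not the shape of any totally real quintic field.

\end{document}
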